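# Shock profiles of arbitrary strength for the classical and relativistic Boltzmann equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the hard-sphere Boltzmann equation has a shock profile for every upstream Mach number greater than one. The same holds for the relativistic Boltzmann equation with constant cross section, at every temperature. The profiles are positive, solve the equation without renormalization, and converge exponentially to their end states.

## 1. Introduction

Li and Zhong [LZ] constructed the Green's function of the relativistic Boltzmann equation and described the sound and diffusion waves generated by a small perturbation of equilibrium. Their work belongs to the programme of Liu and Yu, a principal aim of which is to understand nonlinear kinetic waves, above all shocks [LY1, LY2, Y]. We settle the existence question for shocks of any amplitude, both for the equation of [LZ] and for classical hard spheres.

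### 1.1 The equations

Let $\kappa=0$ in the classical case and $\kappa=1$ in the relativistic case. For a momentum $p=(p_1,p_\perp)\in\mathbb R^3$, put $\langle p\rangle=\sqrt{1+|p|^2}$ and
$$\gamma=\sqrt{1+\kappa|p|^2},\qquad T=\frac{|p|^2}{1+\gamma},\qquad v=\nabla T=\frac p\gamma,\qquad \ell=\frac{\langle p\rangle}{\gamma}\ge\max(1,|v|).$$
Here $T$ is the kinetic energy and $v$ is the velocity. A star denotes evaluation at a second momentum $q$. Set
$$z=p+q,\qquad g^2=|p-q|^2-\kappa(T-T_*)^2,\qquad s=4+\kappa g^2,\qquad B=\frac{g\sqrt s}{2\gamma\gamma_*},$$
$$p',q'=\frac z2\pm\frac g2\mathsf A\sigma,\qquad \mathsf A=\Big(I+\kappa\frac{z\otimes z}{s}\Big)^{1/2},\qquad \sigma\in\mathbb S^2 .$$
With $d\sigma$ the uniform probability measure, define
$$Q_+(f_1,f_2)(p)=\iint Bf_1(p')f_2(q')\,d\sigma\,dq,\qquad \nu_f(p)=\int Bf_*\,dq.$$
The stationary Boltzmann equation is
$$v_1\partial_xF=Q_+(F,F)-\nu_FF,\qquad x\in\mathbb R.\tag{1}$$
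Up to the unit of length, this is the hard-sphere equation if $\kappa=0$, and the hard-ball equation of [LZ] if $\kappa=1$.

A function is *axisymmetric* if it depends only on $p_1$ and $|p_\perp|$. The axisymmetric Maxwellians, with density $n$, velocity $u$ and temperature $\theta$, are
$$\frac{n}{(2\pi\theta)^{3/2}}e^{-|p-u\mathbf e_1|^2/2\theta}\quad(\kappa=0),\qquad \frac{n}{4\pi\theta K_2(1/\theta)}\exp\Big(-\frac{\gamma-up_1}{\theta\sqrt{1-u^2}}\Big)\quad(\kappa=1),$$
where $K_j$ are the modified Bessel functions. The sound speed is given by $c_s^2=5\theta/3$ if $\kappa=0$. If $\kappa=1$, it is given by
$$c_s^2=\frac{\theta c_p}{h(c_p-1)},\qquad h=\frac{K_3(1/\theta)}{K_2(1/\theta)},\qquad c_p=\frac{dh}{d\theta}.$$
Equation (1) conserves the fluxes
$$J(f)=(m,P,E)=\int v_1\,(1,p_1,T)\,f\,dp .$$
The Rankine–Hugoniot condition for two Maxwellians is $J(M_+)=J(M_-)$.

Let $L^1_k$ have the norm $\|f\|_k=\int\langle p\rangle^k|f|\,dp$. With $d\mu=B\,dp\,dq\,d\sigma$, the entropy production is
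$$D(f)=\frac14\int j(ff_*,f'f'_*)\,d\mu,\qquad j(a,b)=(a-b)\log\frac ab.$$

### 1.2 The result

**Theorem.** *Let $\kappa\in\{0,1\}$. Let $M_-$ be any axisymmetric Maxwellian with $u_->c_s(\theta_-)$, and let $M_+$ be the unique other axisymmetric Maxwellian with $J(M_+)=J(M_-)$. There are an axisymmetric function $F(x,p)$, positive almost everywhere, and a number $\beta>0$ such that the following hold.*

1. *For every $k$, $F\in C_b(\mathbb R;L^1_k)$ and $v_1F\in C^1(\mathbb R;L^1_k)$, and (1) holds in $L^1_k$ at every $x$. Also, $F(x)$ is bounded in $L^{26/25}(\mathbb R^3)$.*
2. *For every $k$, $\ \|F(x)-M_\pm\|_k\le C_ke^{-\beta|x|}$ when $\pm x\ge0$.*
3. $\displaystyle\int_{\mathbb R}D(F(x))\,dx=\int v_1(M_-\log M_--M_+\log M_+)\,dp>0.$

A Galilean or Lorentz transformation brings any planar Lax shock of the corresponding Euler system to this form. So every such shock has a Boltzmann travelling wave. We make no claim about uniqueness, stability, or other collision kernels.

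### 1.3 Previous results

For the Navier–Stokes equations, profiles of all amplitudes go back to Gilbarg [Gi]. For the Boltzmann equation, the known results require a sufficiently weak shock.

- Nicolaenko–Thurber [NT] and Caflisch–Nicolaenko [CN] constructed weak profiles. Liu–Yu [LY1] proved their positivity. Sharper constructions are in [MZ, LY2, PZ].
- Weak profiles were recently constructed for the Landau equation [ABN], for non-cutoff kernels [W], and for mixtures and soft potentials [DLZ].
- Large profiles were known for simplified models, such as the Broadwell model [C] and scalar BGK-type models [Go, CS].

Zumbrun [Z] describes the existence and description of large-amplitude Boltzmann shocks as perhaps the fundamental open problem of the theory; see also [ABN]. For the relativistic Boltzmann equation I know of no earlier construction of shock profiles.

### 1.4 Method

We solve (1) on $[0,L]$ with inflow $M_-$ on the left and $\lambda M_-$ on the right. The number $\lambda$ is an unknown, chosen so that $F(0)$ is at a prescribed small distance from $M_-$. The fluxes are then close to $J(M_-)$, although the solution need not be close to $M_-$.

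The main work is to obtain bounds independent of $L$. A Povzner inequality with a weight singular at $p_1=0$ controls large momenta (§3). A nonzero energy flux forces $D\ge c\rho\log\rho$ wherever the density $\rho$ is large, and this is just enough to bound $\rho$ (§4). Degree theory then gives slab solutions (§5).

As $L\to\infty$, the relative entropy flux prevents these solutions from relaxing to a state near the supersonic $M_-$. They must therefore contain a shock (§6). Exponential convergence is proved in §7.

Several ideas have precedents. Slabs, a normalization and degree theory are used for combustion fronts in [BNS]. Arkeryd and Nouri [AN] used entropy production to control concentration at small $p_1$. Sign arguments for entropy fluxes appear in [BR, BGS]. The bound on plane integrals of $Q_+$ goes back to Carleman, and compactness of $Q_+$ to P.-L. Lions; we prove the versions we need.

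Throughout, $c$ and $C$ denote positive constants that depend only on $M_-$, unless another dependence is indicated.

## 2. Collisions and equilibria

We use the following standard kinematic facts [CIP, CK, S]. The measure $d\mu$ is invariant under exchange of the two particles, and under exchange of $(p,q)$ with $(p',q')$. Collisions preserve $z$ and $T+T_*$, and these determine $g$ and $\mathsf A$. We have $p'=p$ for some $\sigma$, and
$$T'=\frac{T+T_*}2+\frac{g}{2\sqrt s}\,z\cdot\sigma.\tag{2}$$
Møller's formula reads
$$B^2=|v-v_*|^2-\kappa|v\times v_*|^2=\gamma^{-2}|v-v_*|^2+\kappa\big(v\cdot(v-v_*)\big)^2.\tag{3}$$
Together with $4\le s\le4\gamma\gamma_*$, this gives
$$B\le|v-v_*|\le\gamma B,\qquad B\le2\ell\ell_*,\qquad \frac g{\gamma\gamma_*}\le B\le\frac g{\sqrt{\gamma\gamma_*}}\le g\le|p-q|.\tag{4}$$
By (3), $B$ is Lipschitz in $p$, uniformly in $q$.

The bilinear map $Q_+$ is symmetric, preserves axisymmetry, and is bounded from $L^1_{k+1}\times L^1_{k+1}$ to $L^1_k$. By Fatou's lemma, $D$ is lower semicontinuous on nonnegative $L^1$ functions.

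**Lemma 1.** *Let $p\ne q$, and let $\sigma$ be uniformly distributed.*

*(a) Each $p_i'$ is uniformly distributed on an interval of length at least $g$ that contains $p_i$. Consequently*
$$\int|p_1'|^{-2/3}d\sigma\le C\max(|p_1|,g)^{-2/3},$$
*and for $f\ge0$ the $p_i$-marginal of $Q_+(f,f)$ is bounded by $\|f\|_0^2$.*

*(b) For $k\ge1$, $\ \int (T')^k\,d\sigma\le(T+T_*)^k/(k+1)$.*

*(c) If $z_\perp\neq0$, the law of $p'$, averaged over rotations about the $p_1$-axis, has a density $\mathsf k_{p,q}\in L^1$. This density depends continuously on $(p,q)$ in $L^1$. For axisymmetric sets $Z$,*
$$B\int_Z\mathsf k_{p,q}\le C|Z|^{1/2}|z_\perp|^{-1/2}.$$

*Proof.* (a) A nonzero linear function of $\sigma$ is uniformly distributed on an interval, and $|\mathsf A\mathbf e_i|\ge1$. The mean of $|t|^{-2/3}$ over an interval $I$ is at most $C(\max_I|t|)^{-2/3}$. The marginal bound follows from $B/g\le1$.

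(b) By (2), $T'$ is uniform on a possibly degenerate interval contained in, and concentric with, $[0,T+T_*]$. Enlarging an interval about its centre increases the mean of a convex function.

(c) On axisymmetric functions, $dp=2\pi\gamma\,dp_1dT$. The projection of $\sigma$ to a plane has density $(2\pi)^{-1}(1-|y|^2)^{-1/2}$ on the unit disc. This density gives mass at most $(a/\pi)^{1/2}$ to a set of area $a$.

The law of $(p_1',T')$ is the image of this density under an affine map with Jacobian
$$\Delta=\frac{g^2}{4\sqrt s}|\mathsf A\mathbf e_1\times z|=\frac{g^2|z_\perp|}{4\sqrt s}.$$
Locally, the affine map can be chosen continuous in $(p,q)$, which gives continuity in $L^1$. Finally, $B\Delta^{-1/2}=s^{3/4}(\gamma\gamma_*)^{-1}|z_\perp|^{-1/2}\le C|z_\perp|^{-1/2}$. ∎

**Lemma 2.** *Let $\mathcal F$ be a family of axisymmetric functions $F\ge0$ satisfying*
$$\|F\|_2\le K,\qquad \sup_{b\in\mathbb R}\int_{|p_2-b|\le\eta}F\le K\eta^{1/3}\quad\text{for all }\eta>0.\tag{5}$$
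*Then $\{Q_+(F,F):F\in\mathcal F\}$ is precompact in $L^1$. Moreover, for $F\in\mathcal F$, axisymmetric $f\ge0$ and axisymmetric $Z$,*
$$\int_ZQ_+(f,F)\le C_K|Z|^{1/8}\int\ell f.\tag{6}$$

*Proof.* By axisymmetry, $Q_+(f,F)=\iint BfF_*\,\mathsf k_{p,q}\,dp\,dq$.

By (4), (5) and Cauchy–Schwarz, the region $|p_2+q_2|\le\eta$ contributes total mass at most $C_K\eta^{1/6}\int\ell f$. By Lemma 1(c), its complement contributes at most $C_K|Z|^{1/2}\eta^{-1/2}\int f$ to the integral over $Z$. Taking $\eta=|Z|^{3/4}$ proves (6).

Now let $f=F$ and $\eta<1$. Consider the compact set where $|p|,|q|\le1/\eta$, $|p-q|\ge\eta$ and $|p_2+q_2|\ge\eta$. Its complement contributes mass at most $C_K\eta^{1/6}$. On the set itself, $\mathsf k_{p,q}$ ranges over a compact subset of $L^1$. Its contribution therefore lies in a fixed multiple of the closed convex hull of that subset and $0$, which is compact. ∎

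The next lemma is classical. The proof follows the method of Desvillettes [D].

**Lemma 3.** *Suppose $0\le f\in L^1_{\rm loc}$, $f\not\equiv0$, and $ff_*=f'f'_*$ a.e. Then $\log f$ is a linear combination of $1,p_1,p_2,p_3,T$. In particular, a nonzero $f\in L^1$ with $D(f)=0$ is a Maxwellian.*

*Proof.* Averaging in $\sigma$ shows that $ff_*$ is a function of $z$ and $T+T_*$. The components of $(v-v_*)\times(\nabla_p-\nabla_q)$ are smooth divergence-free vector fields whose flows preserve these quantities. So they annihilate $ff_*$ in the sense of distributions.

Testing against $\psi(q)\in C_c^\infty$ gives
$$(a_\psi v-b_\psi)\times\nabla f=f\,(v\times c_\psi-d_\psi),\qquad (a_\psi,b_\psi)=\int(1,v)\psi f,$$
with constant vectors $c_\psi,d_\psi$. The functions $1,v_1,v_2,v_3$ are linearly independent on any set of positive measure. Hence we can arrange $(a_\psi,b_\psi)=(0,\mathbf e_i)$ for each $i$.

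It follows that $\nabla f=f\,(\xi+\mathsf Lv)$ for a constant vector $\xi$ and a constant matrix $\mathsf L$. Thus $f$ is smooth and nowhere zero. The vector-field identity becomes $(v-v_*)\times\mathsf L(v-v_*)=0$, so $\mathsf L$ is a multiple of the identity. ∎

Let $V=\operatorname{span}\{1,p_1,T\}$ and $J_-=J(M_-)=(m_-,P_-,E_-)$. Since $g^2=2(T+\gamma T_*-p\cdot q)$, every axisymmetric $f$ with $J(f)=J$ satisfies
$$\frac12\int v_{*1}\,g^2f_*\,dq=\Gamma_J(p):=mT+E\gamma-Pp_1.\tag{7}$$

**Lemma 4.** *(a) Exactly one axisymmetric Maxwellian $M_+\ne M_-$ has flux $J_-$. It satisfies $0<u_+<c_s(\theta_+)$.*

*(b) The quadratic form $\chi\mapsto\int v_1\chi^2M$ on $V$ is positive definite for $M=M_-$ and nondegenerate for $M=M_+$.*

*(c) $\Gamma_{J_-}(p)>0$ for all $p$.*

*Proof.* In the coefficients of $\log M$, the Euler system is symmetric hyperbolic, with quadratic forms $\int\chi^2M$ and $\int v_1\chi^2M$. The eigenvalues of the second relative to the first are therefore the characteristic speeds $u$ and $(u\pm c_s)/(1\pm\kappa uc_s)$. So (b) follows from (a). We prove (a) and (c).

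*Case $\kappa=0$.* Here $m=nu$, $P/m=u+\theta/u$ and $2E/m=u^2+5\theta$. Eliminating $\theta$ gives a quadratic equation for $u$. Its second root is
$$u_+=\frac{u_-}4+\frac{5\theta_-}{4u_-}\in(0,u_-),$$
and $\theta_+=u_+(P/m-u_+)>0$. The same formula with the states exchanged shows that $u_+^2<5\theta_+/3$. Part (c) follows from $2mE-P^2=n^2\theta(3u^2-\theta)>0$ at $M_-$.

*Case $\kappa=1$.* With $w=u/\sqrt{1-u^2}$, the fluxes are [CK]
$$m=nw,\qquad \varpi:=P/m=hw+\theta/w,\qquad b:=1+E/m=h\sqrt{1+w^2}.$$
Put $y=h/\theta$. The Bessel recurrences give $y>4$ and $\theta^2c_p=1+5h\theta-h^2$. Also $c_p>1$, because $\theta^2(c_p-1)$ is the variance of the energy in the rest frame. With a dot denoting $\theta\,d/d\theta$, we get
$$\dot y=c_p-y,\qquad \dot c_p=3c_p-y(2c_p-5).$$

If $c_p<5/2$ somewhere, then $\dot c_p>3$ for all smaller $\theta$, which contradicts $c_p>1$. So $c_p\ge5/2$, and hence $\dot c_p\le20-5c_p$. Thus $\theta^5(c_p-4)$ is nonincreasing. It tends to $0$ as $\theta\to0$, so $c_p\le4$.

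It follows that $c_s^2\le5/12$ and
$$\frac{1-c_s^2}{c_s^2}\,\theta\frac{d}{d\theta}\log\frac{h^2}{1-c_s^2}=2c_p-1-\frac{3c_p}y-\frac{\dot c_p}{c_p(c_p-1)}\ge\frac{17}8-2>0.$$

Fix $m$ and $b$ at their values for $M_-$. Then $w$ and $\varpi$ are functions of $\theta$ on the interval where $h<b$, and
$$\frac{d\varpi}{d\theta}=\frac{c_p-1}{w}\Big(\frac{c_s^2}{u^2}-1\Big),\qquad u^2=1-\frac{h^2}{b^2}.$$
This derivative has the sign of the strictly increasing function $h^2/(1-c_s^2)-b^2$. It is negative at $\theta_-$, while $\varpi\to\infty$ as $h\uparrow b$. So the value $\varpi(\theta_-)$ is taken exactly once more, at a subsonic state. This proves (a).

At $M_-$ we have $w^{-2}<c_s^{-2}<y$ and $c_p<y$. Hence
$$b^2-\varpi^2-1=\theta^2(3y-c_p-w^{-2})>0.$$
Therefore $\Gamma_{J_-}=m(b\gamma-\varpi p_1-1)\ge m(\sqrt{b^2-\varpi^2}-1)>0$. ∎

## 3. Estimates in a slab

### 3.1 Admissible solutions

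Let $f\ge0$ be axisymmetric, with $m\ge m_-/2$ and $P\le2P_-$. Write $\rho=\int f$ and $\bar u=m/\rho$. By Cauchy–Schwarz,
$$m\le\int|v_1|f\le\sqrt{\rho P},\qquad\text{so}\qquad \rho\ge c.\tag{8}$$
Jensen's inequality, applied to $p_1v_1\ge v_1^2(1-\kappa v_1^2)^{-1/2}$, gives $\bar u(1-\kappa\bar u^2)^{-1/2}\le P/m$. Thus $\bar u\le u_0$ for a constant $u_0$ with $\kappa u_0<1$.

By (3), $B$ is convex in $v_*$. Another application of Jensen's inequality gives
$$\nu_f\ge\rho\big((v_1-\bar u)^2+(1-\kappa\bar u^2)|v_\perp|^2\big)^{1/2}\ge c\rho\,|v-\bar u\mathbf e_1|.\tag{9}$$
Fix $R_0\ge1$ such that $|v|>u_0$ when $|p|=R_0$. Then
$$\nu_f\ge c_0\rho|v|\qquad\text{if }|p|\ge R_0\text{ or }|p_\perp|\ge|p_1|.\tag{10}$$

By Lemma 4(c), we can fix $\epsilon_0>0$ such that $|J-J_-|\le\epsilon_0$ implies
$$m\ge m_-/2,\qquad P\le2P_-,\qquad \min_{|p|\le R_0}\Gamma_J\ge c.\tag{11}$$
In particular, it implies $E=\Gamma_J(0)\ge c$. Also fix $\Lambda\ge2$ with
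$$\Lambda\int_{p_1<0}p_1v_1M_->2P_-.\tag{12}$$

For $1\le N\le\infty$, let $S_N(f)=\min\{Q_+(f,f),\,N|v_1|M_-\}$.

**Definition.** An axisymmetric $F\ge0$ is *admissible* if, for some $L>0$, $N\in[1,\infty]$ and $\lambda\in[1,\Lambda]$, it belongs to $C([0,L];L^1_k)$ for all $k$, satisfies $|J(F(x))-J_-|\le\epsilon_0$ for all $x$, and solves
$$v_1\partial_xF+\nu_FF=S_N(F),\qquad F(0)|_{p_1>0}=M_-,\qquad F(L)|_{p_1<0}=\lambda M_-.\tag{13}$$
It is *exact* if $N=\infty$.

The equation is understood in integrated form. Thus $F(\cdot,p)$ is absolutely continuous for a.e. $p$, and Duhamel's formula holds. We write $\nu=\nu_F$, $Q_+=Q_+(F,F)$ and $\rho(x)=\int F(x)$. **All constants below are independent of $L$, $N$ and $\lambda$.**

### 3.2 Flux moments and the collision frequency

**Proposition 5.** *There are constants $C_k$ and $\nu_0>0$ such that every admissible $F$ satisfies, at every $x$,*
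$$\int_{|p|\ge1}|v_1||p|^kF\le C_k\quad\text{for all }k,\qquad \nu\ge\nu_0\ell.$$

*Proof.* For large $k$, let $\varphi=T^k|p_1|^{-1/3}$ and $W=\int|v|\varphi F$.

*Loss term.* On the set not covered by (10), we have $|v|\varphi\le C_kp_1v_1$. Therefore
$$\int\nu F\varphi\ge c_0\rho W-C_k\rho.\tag{14}$$

*Gain term.* By Cauchy–Schwarz, Lemma 1(a,b) and symmetry,
$$\int Q_+\varphi\le\frac C{\sqrt k}\iint_{|q|\le|p|}B\,(T+T_*)^k\max(|p_1|,g)^{-1/3}FF_*,\tag{15}$$
with $C$ independent of $k$.

Since $Bg^{-1/3}\le B^{2/3}$, the right side is bounded on $[0,L]$ for each given $F$. Integrating (13) along characteristics then shows that $\nu F\varphi$ is integrable in $(x,p)$. Hence $W<\infty$ a.e., and the functions
$$Y_\pm(x)=\int_{\pm p_1>0}|v_1|\varphi F$$
are absolutely continuous.

In (15) we have $B\le2|v|$. The region $T_*\le T/k$ thus contributes at most $Ck^{-1/2}\rho W$.

In the remaining region, $|p|/k\le|q|\le|p|$. There (4) gives
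$$Bg^{-1/3}\le(2|v|)^{2/3}(\gamma\gamma_*)^{-1/6}\le C_k|v||p|^{-1/3}.$$
So the integrand is at most $C_k\omega FF_*$, where $\omega=|v|T^k|p|^{-1/3}\le|v|\varphi$. Also $\omega\le C_k\omega_*$ in this region. Given $\delta<1<R$, split it into three parts.

- If $|p_1|\le\delta|p|$, then $\omega\le\delta^{1/3}|v|\varphi$. The contribution is at most $C_k\delta^{1/3}\rho W$.
- If $|p_1|>\delta|p|$ and $|p|>R$, then $p_1v_1\ge\delta^2R/2$. Such $p$ carry $F$-mass at most $C/(\delta^2R)$. Using $\omega\le C_k\omega_*$ and (8), the contribution is at most $C_k\rho W/(\delta^2R)$.
- If $|p_1|>\delta|p|$ and $|p|\le R$, then $\omega\le C_{k,\delta,R}\,p_1v_1$. The contribution is at most $C_{k,\delta,R}\,\rho$.

Choose $k$ large, then $\delta$ small, then $R$ large. Together with (14), this gives
$$2\int Q_+\varphi-\int\nu F\varphi\le\rho\,(C_k-c_0W/2).$$

*Comparison.* Put $Z_+=2Y_+-Y_-$ and $Z_-=Y_+-2Y_-$, so that $|Z_\pm|\le2W$. Testing (13) with $(1+\mathbf 1_{\pm p_1>0})\varphi$ gives
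$$\frac{dZ_\pm}{dx}\le\rho\,(C_k-c_0|Z_\pm|/4).$$
Thus each $Z_\pm$ decreases wherever its modulus is large.

The inflow data give $Z_+(0)\le C_k$ and $Z_-(L)\ge-C_k$. Arguing forward for $Z_+$ and backward for $Z_-$, we obtain $Z_+\le C_k$ and $Z_-\ge-C_k$ on $[0,L]$. Hence $Y_++Y_-=Z_+-Z_-\le C_k$. As $k$ can be arbitrarily large, the moment bounds follow.

*Collision frequency.* For $|p|\ge R_0$, use (8) and (10). For $|p|\le R_0$, split the integral in (7) at $|q|=R\ge R_0$. By (11), (4) and the moment bound,
$$c\le\Gamma_J(p)\le C_R\,\nu(p)+C/R.$$
Take $R$ large. ∎

### 3.3 Marginals

Let $A=\max_x\rho(x)$, and let $\bar Q(y,t)=\int Q_+(y,t,p_\perp)\,dp_\perp$. By Lemma 1(a), $\bar Q(y,t)\le\rho(y)^2$.

Suppose that $\nu(y,p)\ge a(y)>0$ for $p$ in a set $\Omega$, with $a$ continuous. Since $\gamma|v_1|=|p_1|$ and $|v_1|\le|p_1|$, Duhamel's formula gives
$$f_\Omega(x,t):=\int\Big(\mathbf 1_\Omega\frac F\gamma\Big)(x,t,p_\perp)\,dp_\perp\le C+\int_0^L\mathcal K\,\bar Q(y,t)\,dy,\tag{16}$$
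where
$$\mathcal K=\frac1{|t|}\exp\Big(-\frac1{|t|}\Big|\int_y^xa\Big|\Big),\qquad \int_0^L\mathcal K\,a(y)\,dy\le2.\tag{17}$$

First take $\Omega=\{|p|\ge R_0\}$ and $a=c\rho$, as (10) permits. Then $f_\Omega\le CA$, and so $\int_\Omega|p_1|^{-1/2}F/\gamma\le CA$. Hölder's inequality and Proposition 5 give
$$\int_{|p|\ge R_0}|p|^kF\le\Big(\int_\Omega\frac{F}{|p_1|^{1/2}\gamma}\Big)^{2/3}\Big(\int_\Omega|p_1|\gamma^2|p|^{3k}F\Big)^{1/3}\le C_kA^{2/3}.\tag{18}$$

Next take $\Omega=\mathbb R^3$ and $a=\nu_0$. Then $f_\Omega\le CA^2$, and so
$$\int|v_1|^{-1/2}F\le\Big(\int\frac F{|p_1|^{3/4}\gamma}\Big)^{2/3}\Big(\int\gamma^{7/2}F\Big)^{1/3}\le C_A.\tag{19}$$
We will combine (19) with the inequality
$$\int|f|\le\Big(\int|v_1|^{-1/2}|f|\Big)^{2/3}\Big(\int|v_1||f|\Big)^{1/3}.\tag{20}$$

### 3.4 A density bound implies compactness

**Proposition 6.** *Let $\mathcal C_A$ be the $L^1$-closure of the set of all values $F(x)$ of admissible solutions with $\max\rho\le A$. Then $\mathcal C_A$ is compact in every $L^1_k$. For $f\in\mathcal C_A$, both $f$ and $Q_+(f,f)$ are uniformly bounded in $L^{26/25}$. Each such solution satisfies*
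$$\|F(x)-F(y)\|_0\le C_A|x-y|^{1/3}.\tag{21}$$

*Proof.* Constants in this proof may depend on $A$. By (18), all moments are bounded. The equation then gives $\int|v_1||F(x)-F(y)|\le C|x-y|$, and (21) follows from (19) and (20).

Since $\nu\ge\nu_0|v_1|$, Duhamel's formula gives
$$|v_1|F(x)\le\Lambda|v_1|M_-+\int_0^Le^{-\nu_0|x-y|}Q_+(y)\,dy.$$
By (19) and (20), for any measurable set $Z$,
$$\int_ZF(x)\le C\Big(\int_Z|v_1|M_-+\sup_y\int_ZQ_+(y)\Big)^{1/3}.\tag{22}$$

Taking $Z=\{|p_2-b|\le\eta\}$ and using Lemma 1(a), we obtain (5). Lemma 2 and (22) then give, for axisymmetric $Z$,
$$\int_ZQ_+\le C|Z|^{1/8},\qquad \int_ZF\le C|Z|^{1/24}.$$
Apply these bounds to the sets $\{Q_+>t\}$ and $\{F>t\}$, which have measure at most $C/t$. Integration in $t$ gives the $L^{26/25}$ bounds. They pass to the closure by Fatou's lemma.

It remains to prove precompactness in $L^1$. The mass outside $\Omega_\delta=\{|p|\le1/\delta,\ |v_1|\ge\delta\}$ is $O(\delta^{1/2})$, so it suffices to work on $\Omega_\delta$.

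The map $(Q,N)\mapsto\min(Q,N|v_1|M_-)$ is continuous on $L^1\times[1,\infty]$. By Lemma 2, the sources $S_N(F(y))$ therefore lie in a fixed compact subset of $L^1$. Since $\nu$ is uniformly Lipschitz in $p$, the functions
$$p\mapsto e^{\nu_0|x-y|/2}\exp\Big(-\frac1{|v_1|}\Big|\int_y^x\nu\Big|\Big)$$
are uniformly bounded and equicontinuous on $\Omega_\delta$.

Consequently, the boundary term in Duhamel's formula lies in a fixed compact subset of $L^1(\Omega_\delta)$. The other term is an integral, against $e^{-\nu_0|x-y|/2}dy$, of elements of a fixed compact set. Taking a closed convex hull finishes the proof. ∎

## 4. The density bound

Define the relative entropy density and the relative entropy flux by
$$H(f|M)=f\log(f/M)-f+M\ge0,\qquad \Phi(f)=\int v_1H(f|M_-)\,dp.$$
By Proposition 6 and Vitali's theorem, $\Phi$ is continuous on each $\mathcal C_A$.

**Lemma 7.** *For an exact admissible solution, $J(F(x))$ is constant, and*
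$$\Phi(F(x))-\Phi(F(y))=\int_x^yD(F)\quad(x\le y),\qquad \int_0^LD(F)\le C.$$

*Proof.* Constancy of $J$ follows from the conservation laws.

For a.e. $p$, the function $F(\cdot,p)$ is positive on $[0,L]$, because its inflow value is positive. Hence
$$v_1\partial_xH(F|M_-)=(Q_+-\nu F)\log(F/M_-).$$
Apply Proposition 6 with $A=\max\rho$. It shows that $v_1H$ is integrable at each $x$, and that $\nu F|\log(F/M_-)|$ and $Q_+\log^+(F/M_-)$ are integrable in $(x,p)$. The remaining term has a sign, so the identity shows that it is integrable too. The usual symmetrization is therefore legitimate, and it gives the entropy identity.

Finally, the boundary conditions give
$$\Phi(F(0))=-\int_{p_1<0}|v_1|H(F(0)|M_-)\le0,\qquad \Phi(F(L))\ge-\int_{p_1<0}|v_1|H(\lambda M_-|M_-).\tag{23}$$
This bounds the total entropy production independently of $A$. ∎

**Lemma 8.** *There is a constant $\rho_1$ such that every admissible $F$ satisfies $D(F(x))\ge c\rho\log\rho$ wherever $\rho=\rho(x)\ge\rho_1$.*

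*Proof.* Put $\delta=\rho^{-3/10}$. For large $\rho$ we have $\bar u\le\delta$. By (9), there is then a constant $K$ such that
$$\nu-4\delta\rho\ge c\rho|v|\qquad\text{when }|v|\ge K\delta.$$

Let $X=\int_{|v|\ge K\delta}|v|F$. Split the energy flux into the regions $|v|<K\delta$, $|p|>R$, and the rest. By (11), (8) and Proposition 5,
$$c\le E\le C\delta^2\sqrt\rho+C/R+R^2X.$$
Since $\delta^2\sqrt\rho=\rho^{-1/10}$, choosing $R$ large shows that $X\ge c$ for large $\rho$.

Let $\Sigma$ be the set of collisions with $|p_1'|\ge\delta$ and $|q_1'|\ge\delta$. Put
$$I=\int_\Sigma FF_*\,d\mu,\qquad I'=\int_\Sigma F'F_*'\,d\mu.$$
For fixed $p,q$, Lemma 1(a) shows that the complement of $\Sigma$ has $\sigma$-measure at most $4\delta/g$. Since $B\le g$,
$$I\ge\iint(B-4\delta)_+FF_*\ge\int_{|v|\ge K\delta}(\nu-4\delta\rho)F\ge c\rho X.$$

The bound on $P$ and Proposition 5 give $\int p_1^2F\le C$. Hence $\int_{|p_1|\ge\delta}F\le C\delta^{-2}$. Exchanging pre- and post-collisional variables, we find
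$$I'\le2\int_{|p_1|\ge\delta}F\int_{|p_1|\ge\delta}|v|F\le C\delta^{-2}(X+\delta^{-1})\le C\rho^{9/10}X.$$

The function $j$ is convex and homogeneous of degree one. By Jensen's inequality, $4D\ge j(I,I')\ge c\rho\log\rho$ for large $\rho$. ∎

**Proposition 9.** *There is a constant $A_0$ such that every exact admissible solution has $\max\rho\le A_0$.*

*Proof.* Suppose that $A=\max\rho=\rho(x)$ is large. Put
$$\mathcal E=\{y:\rho(y)>A^{1/4}\},\qquad \delta=(\log A)^{-2}.$$
Lemmas 7 and 8 give
$$\int_{\mathcal E}\rho\,dy\le\frac C{\log A}.\tag{24}$$

Use (16) with $\Omega=\{|p|\le R_0\}$ and $a(y)=\min_\Omega\nu(y,\cdot)\ge\nu_0$. For $r\in\Omega$, (4) gives
$$B(p,q)\le|v(p)-v(r)|+|v(q)-v(r)|\le C\big(B(r,p)+B(r,q)\big).$$
Choosing $r$ to attain the minimum, we obtain
$$\int\bar Q(y,t)\,dt=\iint BFF_*\le C\rho(y)a(y).\tag{25}$$

We estimate $\iint_{|t|\le R_0}\mathcal K\bar Q\,dy\,dt$ by covering the domain with four regions. In the first three we use (17).

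1. If $|t|\le A^{-2}$, use $\bar Q\le CA^2a$. The contribution is at most $C$.
2. If $y\notin\mathcal E$, use $\bar Q\le CA^{1/2}a$. The contribution is at most $CA^{1/2}$.
3. If $A^{-2}<|t|\le\delta a(y)/A$, use $\bar Q\le A^2\le\delta Aa(y)/|t|$. The contribution is at most $C\delta A\log A$.
4. If $y\in\mathcal E$ and $|t|>\delta a(y)/A$, use $\mathcal K\le1/|t|$ and split at $|t|=a(y)/A$. By $\bar Q\le\rho^2$ and (25),
$$\int_{|t|>\delta a/A}\frac{\bar Q}{|t|}\,dt\le2\rho^2\log\frac1\delta+CA\rho\le CA\rho\log\frac1\delta.$$
By (24), the contribution is at most $CA\log(1/\delta)/\log A$.

Since $\gamma$ is bounded on $\Omega$, adding (18) yields
$$A\le CA^{2/3}+CA\,\frac{\log\log A}{\log A}.$$
This bounds $A$. ∎

## 5. Existence in a slab

Let $d_0=\|M_-\mathbf 1_{p_1<0}\|_3$, and note that $|J(f)|\le2\|f\|_3$.

**Proposition 10.** *For every $L>0$ and $0<\epsilon<\min(1,d_0,\epsilon_0/4)$, there is an exact admissible solution on $[0,L]$ with $\|F(0)-M_-\|_3=\epsilon$.*

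*Proof.* **Step 1: a compact map.** Fix a finite $N$ and put $b_N=\Lambda+NL$. Let $\mathcal X$ be the Banach space of axisymmetric functions in $C([0,1];L^1_3)$. For $F\in\mathcal X$, set $\hat F=\min(|F|,b_NM_-)$.

For $\tau\in[0,1]$ and $\lambda\in[1,\Lambda]$, let $G=\mathcal G(\tau,F,\lambda)$ solve the linear problem
$$v_1\partial_xG=\tau L\big(S_N(\hat F)-\nu_{\hat F}G\big),\qquad G(0)|_{p_1>0}=M_-,\qquad G(1)|_{p_1<0}=\lambda M_-.$$
Then $0\le G\le b_NM_-$. So the part of $G$ outside $\Omega_\delta$ is uniformly small in $\mathcal X$ as $\delta\to0$.

On $\Omega_\delta$, Duhamel's formula shows that $G$ depends continuously on $(\tau,F,\lambda)$ and is uniformly Lipschitz in $x$. The functions $\hat F(x)$ satisfy (5), with a constant depending on $b_N$. As in Proposition 6, the values $G(x)$ therefore lie in a compact subset of $L^1(\Omega_\delta)$. No lower bound on $\nu_{\hat F}$ is needed, since the interval is fixed. Thus $\mathcal G$ is continuous and has precompact range.

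**Step 2: the degree.** Let $\mathcal U_N\subset\mathcal X\times\mathbb R$ be the bounded open set defined by $\|F\|_{\mathcal X}<b_N\|M_-\|_3+1$ and
$$\max_x\|F(x)\|_0<A_0+1,\qquad \max_x|J(F(x))-J_-|<\epsilon_0,\qquad 1<\lambda<\Lambda.\tag{26}$$
On its closure, consider the compact perturbation of the identity
$$\Xi_\tau(F,\lambda)=\big(F-G,\ \|G(0)-M_-\|_3-\epsilon\big).$$

At $\tau=0$ we have $G=M_-+(\lambda-1)M_-\mathbf 1_{p_1<0}$, and the second component is $(\lambda-1)d_0-\epsilon$. So $\Xi_0$ is the restriction of an invertible affine map. Its zero lies in $\mathcal U_N$; here we use $\|M_-\|_0\le A_0$, which holds because $M_-$ is itself an exact admissible solution. The Leray–Schauder degree of $\Xi_0$ is therefore $\pm1$.

By homotopy invariance, there are $\tau_N\in(0,1]$ and a zero $(F_N,\lambda_N)\in\overline{\mathcal U_N}$ of $\Xi_{\tau_N}$ such that
$$\tau_N=1\qquad\text{or}\qquad(F_N,\lambda_N)\in\partial\mathcal U_N.\tag{27}$$
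At a zero, $\hat F_N=F_N$. After rescaling to $[0,\tau_NL]$, the function $F_N$ is thus admissible, with density at most $A_0+1$.

**Step 3: removing the truncation.** By Proposition 6 and Arzelà–Ascoli, along a subsequence $(\tau_N,\lambda_N)\to(\tau,\lambda)$ and $F_N\to F$ in $C([0,1];L^1_k)$ for all $k$. The limit solves
$$v_1\partial_xF=\tau L\big(Q_+(F,F)-\nu_FF\big),$$
has the prescribed inflow, and satisfies $\|F(0)-M_-\|_3=\epsilon$.

We claim that $(F,\lambda)$ satisfies the strict inequalities (26). If $\tau=0$, it is the zero of $\Xi_0$, and the claim is known. If $\tau>0$, it rescales to an exact admissible solution, and we check each inequality.

- Proposition 9 gives $\rho\le A_0$.
- Conservation gives $|J(F(x))-J_-|\le2\epsilon<\epsilon_0$.
- If $\lambda=\Lambda$, then (12) gives $P>2P_-$ at the right endpoint. This contradicts (11).
- If $\lambda=1$, then (23) and the monotonicity of $\Phi$ force $\Phi(F(0))=0$. Hence $F(0)=M_-$, which contradicts $\epsilon>0$.

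This proves the claim. So $(F_N,\lambda_N)\in\mathcal U_N$ for large $N$, and (27) gives $\tau_N=1$. Hence $\tau=1$. ∎

## 6. Construction of the shock

Let $\mathcal C=\mathcal C_{A_0}$. Call a solution of (1) on an interval *controlled* if it takes values in $\mathcal C$, satisfies (21) with the constant $C_{A_0}$, and obeys
$$\Phi(F(y))+\int_x^yD(F)\le\Phi(F(x))\qquad(x\le y).\tag{28}$$
The solutions of Proposition 10 are controlled.

By Arzelà–Ascoli, a sequence of controlled solutions on fixed or expanding intervals has a locally uniformly convergent subsequence. The limit is controlled, because $\Phi$ is continuous on $\mathcal C$ and $D$ is lower semicontinuous. Since $\Phi$ is bounded on $\mathcal C$, every controlled solution has finite total entropy production.

*Every limit point of a controlled solution at an infinite end is a Maxwellian with the same flux.* Indeed, a subsequence of the corresponding translates converges to a solution on $\mathbb R$ with $D=0$ a.e. By lower semicontinuity, $D=0$ at every point. Now apply (8) and Lemma 3.

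**Step 1: half-line solutions.** Let $L\to\infty$ in Proposition 10. We obtain a controlled solution $F^\epsilon$ on $[0,\infty)$ with
$$F^\epsilon(0)|_{p_1>0}=M_-,\qquad \|F^\epsilon(0)-M_-\|_3=\epsilon.$$
These conditions imply $\Phi(F^\epsilon(0))<0$. Let $M^\epsilon\in\mathcal C$ be a limit point of $F^\epsilon$ at $+\infty$. It is a Maxwellian, and
$$\Phi(M^\epsilon)<0,\qquad |J(M^\epsilon)-J_-|\le2\epsilon.\tag{29}$$

**Step 2: $M^\epsilon\to M_+$ as $\epsilon\to0$.** Any limit point of $M^\epsilon$ has $D=0$ and flux $J_-$. By Lemmas 3 and 4, it is $M_-$ or $M_+$.

Suppose that $M^\epsilon\to M_-$ along a sequence, which we may take to converge a.e. Then $M^\epsilon=M_-e^{\chi_\epsilon}$, with $\chi_\epsilon\to0$ in the finite-dimensional space $V$. By Lemma 4(b),
$$\Phi(M^\epsilon)=\frac12\int v_1\chi_\epsilon^2M_-+O(|\chi_\epsilon|_V^3)\ge0$$
for small $\epsilon$. This contradicts (29). Hence $M^\epsilon\to M_+$, and
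$$\Phi(M_+)\le0=\Phi(M_-).\tag{30}$$

**Step 3: centring.** For small $\epsilon$, continuity gives a point $x_\epsilon>0$ with
$$\|F^\epsilon(x_\epsilon)-M_-\|_0=\tfrac12\|M_+-M_-\|_0.$$
If $x_\epsilon\to\infty$ along a sequence $\epsilon\to0$, take a limit of $F^\epsilon(x_\epsilon+\cdot)$.

Otherwise, pass to a sequence along which both $x_\epsilon$ and $F^\epsilon$ converge. The limit equals $M_-$ at $x=0$, for both signs of $p_1$. Extend it by $M_-$ to $x<0$, and translate by $\lim x_\epsilon$.

In both cases we obtain a controlled solution $F$ on $\mathbb R$, with flux $J_-$ and $F(0)\notin\{M_-,M_+\}$.

**Step 4: the end states.** The limit points of $F$ at either end lie in $\{M_-,M_+\}$. By continuity and compactness, both limits $F(\pm\infty)$ exist.

By Lemma 4(a), $F(0)$ is not a Maxwellian, so $D(F(0))>0$. Lower semicontinuity gives $\int D(F)>0$. By (28), $\Phi(F(-\infty))>\Phi(F(+\infty))$. In view of (30), this forces
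$$F(-\infty)=M_-,\qquad F(+\infty)=M_+.$$
The regularity in part 1 of the Theorem follows from Proposition 6 and the equation.

**Step 5: positivity and entropy.** For a.e. $x$ we have $D(F(x))<\infty$. At such $x$, the products $FF_*$ and $F'F_*'$ vanish on the same set, up to null sets. Lemma 3, applied to the indicator of $\{F(x)>0\}$, shows that $F(x)>0$ a.e.

Since $v_1\partial_xF\ge-C\ell F$, positivity propagates along characteristics. Thus $F(\cdot,p)>0$ on all of $\mathbb R$ for a.e. $p$. The proof of Lemma 7 now gives equality in (28). Let the endpoints tend to infinity and use $J(M_+)=J(M_-)$. This proves part 3.

## 7. Exponential convergence

We use one result from linear theory: the spectral gap of the linearized collision operator. See [CIP] for $\kappa=0$ and [DE] for $\kappa=1$. For a Maxwellian $M$, it states that
$$\int(\mathcal L\phi)^2d\mu\ge c_M\int\ell\,(\phi-\Pi\phi)^2dp.\tag{31}$$
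Here
$$\mathcal L\phi=\sqrt{M_*'}\,\phi'+\sqrt{M'}\,\phi_*'-\sqrt{M_*}\,\phi-\sqrt M\,\phi_*,$$
and $\Pi$ is the $L^2$-projection onto $\sqrt M\operatorname{span}\{1,p_1,p_2,p_3,T\}$. A change of frame reduces the case of a moving Maxwellian to that of one at rest.

We treat $M=M_+$ and $x\to+\infty$. The argument at the other end is the same, with the orientation reversed. Put
$$\phi=\sqrt F-\sqrt M,\qquad G=\phi^2,\qquad d(x)=\int\ell G\,dp.$$
Since $G\le|F-M|$, all moments of $G$ are bounded on $\mathbb R$ and tend to zero at $+\infty$.

**Step 1: $d\le CD(F)$ for large $x$.** We have $j(a,b)\ge4(\sqrt a-\sqrt b)^2$, and
$$\sqrt{F'F_*'}-\sqrt{FF_*}=\mathcal L\phi+\phi'\phi_*'-\phi\phi_*,\qquad \int\phi^2\phi_*^2\,d\mu\le2d^2.$$
So (31) gives $\int\ell(\phi-\Pi\phi)^2\le C(D(F)+d^2)$.

For $\chi\in V$, equality of the fluxes gives
$$2\int v_1\chi\sqrt M\,\phi=-\int v_1\chi G=O\big(d^{1/2}\|G\|_6^{1/2}\big)=o(d^{1/2}).$$
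By axisymmetry, $\Pi\phi\in\sqrt M\,V$. The nondegeneracy in Lemma 4(b) therefore gives
$$\int\ell(\Pi\phi)^2\le C\int(\phi-\Pi\phi)^2+o(d).$$
Hence $d\le CD(F)$ for large $x$. After a translation, this holds for all $x\ge0$. In particular, $\int_0^\infty d<\infty$.

**Step 2: a bound on the entropy flux.** Write $[f](x)=\int_{\mathbb R}e^{-\nu_0|x-y|/2}f(y)\,dy$. We claim that
$$\int|v_1|H(F(x)|M)\,dp\le C[d](x).\tag{32}$$

The equation and the arithmetic–geometric mean inequality give
$$v_1\partial_xG+\nu G=Q_++\nu M-\sqrt M\Big(\frac{Q_+}{\sqrt F}+\nu\sqrt F\Big)\le\big(\sqrt{Q_+}-\sqrt{\nu M}\big)^2.$$
The triangle inequality in $L^2(B\,dq\,d\sigma)$ gives
$$\big(\sqrt{Q_+}-\sqrt{Q_+(M,M)}\big)^2\le2Q_+(G,F+M),\qquad (\sqrt\nu-\sqrt{\nu_M})^2\le\nu_G.$$
Since $Q_+(M,M)=\nu_MM$, we conclude that
$$v_1\partial_xG+\nu_0\ell G\le\mathcal R:=4Q_+(G,F+M)+2M\nu_G.$$

The function $v_1G$ is bounded in $L^1$, so integration along characteristics from infinity gives
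$$|v_1|G(x)\le\int_{\mathbb R}e^{-\nu_0\ell|x-y|/|v_1|}\,\mathcal R(y)\,dy.$$
As $\ell\ge|v_1|$, it follows that
$$|v_1|G\le[\mathcal R],\qquad [\ell G]\le\frac4{\nu_0}[\mathcal R].\tag{33}$$

By Lemma 1(b), $B\le2\ell\ell_*$ and $(T+T_*)^k\le3T^k+C_kT_*^k$, we have
$$\int\mathcal R\le Cd,\qquad \int T^k\mathcal R\le\frac Ck\int\ell T^kG+C_kd,$$
with $C$ independent of $k$. Apply $[\,\cdot\,]$ and fix $k$ large. The second inequality of (33) lets us absorb the term with the factor $C/k$. The first inequality of (33) then gives
$$\int|v_1|(1+T)G\le C[d].\tag{34}$$

The functions $F(y)+M$ satisfy (5) uniformly in $y$. So (6) gives $\int_Z\mathcal R(y)\le C|Z|^{1/8}d(y)$ for axisymmetric $Z$. Take $Z=\{F(x)>t\}$, which has measure at most $A_0/t$. By (33),
$$\int|v_1|G\log^+F=\int_1^\infty\frac{dt}t\int_{F(x)>t}|v_1|G\le C[d].\tag{35}$$

Finally,
$$H(F|M)\le CG\big(1+\log^+(F/M)\big)\le CG\,(1+T+\log^+F).$$
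Thus (34) and (35) prove (32).

**Step 3: decay.** Since $J(F)=J(M)$, we have $\Phi(F)-\Phi(M)=\int v_1H(F|M)$. Steps 1 and 2, together with (28), give
$$\int_x^\infty d\le C[d](x)\qquad(x\ge0).$$
Multiply by $w(x)=e^{\alpha\min(x,R)}$, where $0<\alpha\le\nu_0/4$ and $R>0$, and integrate over $x\ge0$. Since $w'\le\alpha w$, Fubini's theorem gives
$$\frac1\alpha\int_0^\infty(w-1)\,d\le C+C\int_0^\infty w\,d,$$
with $C$ independent of $\alpha$ and $R$.

Fix $\alpha$ small and let $R\to\infty$. We obtain $\int_0^\infty e^{\alpha x}d(x)\,dx<\infty$, and hence $[d](x)\le Ce^{-\alpha x}$ for $x\ge0$.

The bound (19) holds on $\mathcal C$ by Fatou's lemma. Combining it with (20) and (34) gives $\int G\le Ce^{-\alpha x/3}$. By Cauchy–Schwarz,
$$\|F(x)-M\|_k\le\Big(2\|F(x)+M\|_{2k}\int G\Big)^{1/2}\le C_ke^{-\alpha x/6}.$$
This proves part 2 and completes the proof of the Theorem. ∎

## References

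- [ABN] D. Albritton, J. Bedrossian, M. Novack, Kinetic shock profiles for the Landau equation, *Ars Inveniendi Analytica* (2026), Paper No. 1.
- [AN] L. Arkeryd, A. Nouri, $L^1$ solutions to the stationary Boltzmann equation in a slab, *Ann. Fac. Sci. Toulouse Math.* 9 (2000), 375–413.
- [BGS] C. Bardos, F. Golse, Y. Sone, Half-space problems for the Boltzmann equation: a survey, *J. Stat. Phys.* 124 (2006).
- [BNS] H. Berestycki, B. Nicolaenko, B. Scheurer, Traveling wave solutions to combustion models and their singular limits, *SIAM J. Math. Anal.* 16 (1985).
- [BR] G. Boillat, T. Ruggeri, On the shock structure problem for hyperbolic system of balance laws and convex entropy, *Contin. Mech. Thermodyn.* 10 (1998).
- [C] R. Caflisch, Navier–Stokes and Boltzmann shock profiles for a model of gas dynamics, *Comm. Pure Appl. Math.* 32 (1979).
- [CIP] C. Cercignani, R. Illner, M. Pulvirenti, *The Mathematical Theory of Dilute Gases*, Springer, 1994.
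- [CK] C. Cercignani, G. M. Kremer, *The Relativistic Boltzmann Equation: Theory and Applications*, Birkhäuser, 2002.
- [CN] R. Caflisch, B. Nicolaenko, Shock profile solutions of the Boltzmann equation, *Comm. Math. Phys.* 86 (1982), 161–194.
- [CS] C. Cuesta, C. Schmeiser, Kinetic profiles for shock waves of scalar conservation laws, *Bull. Inst. Math. Acad. Sin. (N.S.)* 2 (2007), 391–408.
- [D] L. Desvillettes, Entropy dissipation rate and convergence in kinetic equations, *Comm. Math. Phys.* 123 (1989).
- [DE] M. Dudyński, M. Ekiel-Jeżewska, On the linearized relativistic Boltzmann equation I, *Comm. Math. Phys.* 115 (1988).
- [DLZ] R. Duan, Z. Li, Z. Zhang, Shock profiles for the cutoff Boltzmann equation of a binary gas mixture, arXiv:2608.23056.
- [Gi] D. Gilbarg, The existence and limit behavior of the one-dimensional shock layer, *Amer. J. Math.* 73 (1951).
- [Go] F. Golse, Shock profiles for the Perthame–Tadmor kinetic model, *Comm. Partial Differential Equations* 23 (1998).
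- [LY1] T.-P. Liu, S.-H. Yu, Boltzmann equation: micro-macro decompositions and positivity of shock profiles, *Comm. Math. Phys.* 246 (2004).
- [LY2] T.-P. Liu, S.-H. Yu, Invariant manifolds for steady Boltzmann flows and applications, *Arch. Ration. Mech. Anal.* 209 (2013).
- [LZ] Y. Li, M. Zhong, Green's function and pointwise space-time behaviors of the three-dimensional relativistic Boltzmann equation, arXiv preprint, 2024.
- [MZ] G. Métivier, K. Zumbrun, Existence and sharp localization in velocity of small-amplitude Boltzmann shocks, *Kinet. Relat. Models* 2 (2009).
- [NT] B. Nicolaenko, J. K. Thurber, Weak shock and bifurcating solutions of the non-linear Boltzmann equation, *J. Mécanique* 14 (1975).
- [PZ] A. Pogan, K. Zumbrun, Center manifolds for a class of degenerate evolution equations and existence of small-amplitude kinetic shocks, *J. Differential Equations* 264 (2018).
- [S] R. M. Strain, Coordinates in the relativistic Boltzmann theory, *Kinet. Relat. Models* 4 (2011).
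- [W] D. Wynter, Shock profiles for the non-cutoff Boltzmann equation with hard potentials, arXiv:2411.00971.
- [Y] S.-H. Yu, Nonlinear wave propagations over a Boltzmann shock profile, *J. Amer. Math. Soc.* 23 (2010), 1041–1118.
- [Z] K. Zumbrun, Invariant manifolds for a class of degenerate evolution equations and structure of kinetic shock layers, arXiv:1612.06489.
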